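\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CP}{\mathbb{CP}}

\title[The sharp diameter bound for K\"ahler manifolds]
{The sharp diameter bound for K\"ahler manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal constant in Myers' theorem for K\"ahler manifolds.
A closed K\"ahler manifold of complex dimension $m\ge 2$ with $\Ric\ge 2(m+1)g$
has diameter less than $2\arctan\sqrt m$.
In every dimension, this value is approached by K\"ahler metrics
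on a quadric blown up at two points.
We also obtain the same bound for the width of a K\"ahler manifold with boundary.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem of K\"ahler geometry is to find the optimal form
of the Riemannian comparison theorems.
Let $(M,g)$ be a closed connected K\"ahler manifold of complex dimension $m$ with
\begin{equation}\label{eq:Ricci}
	\Ric\ge 2(m+1)g.
\end{equation}
Equality holds for $\CP^m$ with holomorphic sectional curvature $4$,
which has diameter $\pi/2$.
Zhang~\cite{Zha22} proved that $\CP^m$ has the largest volume under \eqref{eq:Ricci}.
It also has the largest diameter if \eqref{eq:Ricci} is replaced by a lower bound
on the holomorphic sectional or bisectional curvature~\cite{Tsu57,LW05};
see~\cite{NZ18,FXY25} for related comparison theorems.
Under \eqref{eq:Ricci} alone, however, $(\CP^1)^m$ has a larger diameter than $\CP^m$
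when $m\ge2$, as noted in~\cite{Liu11}.
This example and Myers' theorem~\cite{Mye41} place the supremum of the diameter between
\begin{equation}\label{eq:old-bounds}
	\pi\sqrt{\frac{m}{2m+2}}
	\qquad\text{and}\qquad
	\pi\sqrt{\frac{2m-1}{2m+2}}.
\end{equation}
Liu~\cite{Liu14} showed that the upper bound can be lowered by some amount depending only on $m$,
and Baudoin and Munteanu~\cite{BM21} gave explicit improvements.
To our knowledge, the optimal bound has not been known for any $m\ge2$.
We determine it in all dimensions.

\begin{theorem}\label{thm:diameter}
	Let $(M,g)$ be a closed connected K\"ahler manifold of complex dimension $m\ge2$
	with $\Ric\ge2(m+1)g$. Then
	\[
		\diam(M,g)<2\arctan\sqrt m.
	\]
\end{theorem}

\begin{theorem}\label{thm:sharpness}
	Let $m\ge2$, and let $X$ be the blow-up of the quadric
	\[
		\{\zeta_+\zeta_-=z_1^2+\dots+z_m^2\}\subset\CP^{m+1}
	\]
	at the two points where $z=0$.
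	There are smooth K\"ahler metrics $g_j$ on $X$ with $\Ric(g_j)\ge2(m+1)g_j$
	whose diameters tend to $2\arctan\sqrt m$.
\end{theorem}

For $m=1$ the constant is $\pi/2$, and the round sphere attains it.
For $m=2$ it is $1.910\ldots$,
while the numbers in \eqref{eq:old-bounds} are $1.813\ldots$ and $2.221\ldots$.

Let us describe the proof of Theorem~\ref{thm:diameter}.
Its starting point is the argument by which Takeuchi~\cite{Tak20},
following Siu~\cite{Siu80} and Sampson~\cite{Sam86},
proved that the CR Paneitz operator of an embeddable CR manifold is nonnegative.
He solves a Dirichlet problem on a K\"ahler surface with boundary
and applies Stokes' theorem to $d^cu\wedge dd^cu$.
The Hodge-Riemann relation gives a sign to the interior term, and hence to the boundary term.
We apply this argument to the complement $\Omega$ of two small balls in $M$,
with the form $d^cu\wedge dd^cu\wedge\omega^{m-2}$.
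Up to a constant factor, this form is dual to a vector field $Y^+$.
A companion field $Y^-$ has the Ricci curvature in its divergence.

To bring in the distance, we solve
\begin{equation}\label{eq:PDE}
	\Delta u=2w(\rho)|\nabla u|
\end{equation}
with boundary values $0$ and $1$, where $\rho$ is a $1$-Lipschitz function, and consider
\begin{equation}\label{eq:V}
	V=h(\rho)Y^++Y^-+l(\rho)|\nabla u|\nabla u.
\end{equation}
We find functions $h$, $l$, and $w$ on an interval of length $2\arctan\sqrt m$
for which $\Div V\ge0$, with $l$ unbounded at both ends.
If $M$ were longer than this interval,
the flux of $V$ through $\partial\Omega$ could be made negative, which is impossible.

Two other ideas enter here.
Equations of the form \eqref{eq:PDE} are due to Hirsch, Kazaras, and Khuri~\cite{HKK22};
together with Zhang~\cite{HKKZ25}, they used them to prove Riemannian width estimates,
including Myers' theorem.
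Munteanu~\cite{Mun09} treated the two parts of the Hessian of a harmonic function separately
in his estimate of the bottom of the spectrum.
The new ingredient is the variable weight $h$ of the Siu-Sampson term.
It solves a Riccati equation and has a double zero at the midpoint of the interval.

The two theorems give the best constant in Liu's diameter estimate.
In particular, Myers' bound cannot be improved for K\"ahler manifolds
by a factor independent of the dimension.

\begin{corollary}
	The supremum of the diameter under \eqref{eq:Ricci}, divided by Myers' bound, equals
	\[
		\frac2\pi\sqrt{\frac{2m+2}{2m-1}}\arctan\sqrt m
		=1-\frac{2}{\pi\sqrt m}+O(m^{-1}).
	\]
\end{corollary}

Our argument also applies to manifolds with boundary,
with no assumption on the curvature of the boundary.

\begin{theorem}\label{thm:width}
	Let $(\Omega,g)$ be a compact connected K\"ahler manifold with smooth boundary,
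	of complex dimension $m\ge2$, with $\Ric\ge2(m+1)g$.
	If $\partial\Omega$ is the disjoint union of nonempty closed sets $\Sigma_0$ and $\Sigma_1$,
	then $d(\Sigma_0,\Sigma_1)\le2\arctan\sqrt m$.
\end{theorem}

Section~\ref{sec:preliminaries} contains the divergence identities and the Dirichlet problem.
In Section~\ref{sec:model}, we construct $h$, $l$, and $w$.
Theorems~\ref{thm:width} and~\ref{thm:diameter} are proved in Section~\ref{sec:diameter}.
Section~\ref{sec:examples}, which can be read independently,
gives the proof of Theorem~\ref{thm:sharpness}.

\section{Preliminaries}\label{sec:preliminaries}

Throughout the paper, $m\ge2$ and $n=m-1$.
We write $\omega=g(J\cdot,\cdot)$ for the K\"ahler form,
$d^c=(\sqrt{-1}/2)(\overline\partial-\partial)$, and $\Delta=\tr\nabla^2$.
All norms are Riemannian.

Split the Hessian of a real function $u$ as $\nabla^2u=S^++S^-$, where
\[
	S^\pm(v,v')=\tfrac12\bigl(\nabla^2u(v,v')\pm\nabla^2u(Jv,Jv')\bigr).
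\]
This splitting is orthogonal, $\tr S^+=\Delta u$, and $dd^cu=S^+(J\cdot,\cdot)$. Set
\[
	Y^\pm=S^\pm(\nabla u)-\tfrac12(\Delta u)\nabla u.
\]

\begin{lemma}\label{lem:divergence}
	For smooth $u$,
	\begin{align}
		\Div Y^+&=|S^+|^2-\tfrac12(\Delta u)^2,\label{eq:div-plus}\\
		\Div Y^-&=|S^-|^2-\tfrac12(\Delta u)^2+\Ric(\nabla u,\nabla u).\label{eq:div-minus}
	\end{align}
\end{lemma}

\begin{proof}
	Since $dd^cu$ is closed, $\nabla_ku_{i\overline j}=\nabla_iu_{k\overline j}$.
	Taking a trace gives $\Div S^+=\frac12d\Delta u$.
	The Ricci identity $\Div\nabla^2u=d\Delta u+\Ric(\nabla u,\cdot)$ then gives
	$\Div S^-=\frac12d\Delta u+\Ric(\nabla u,\cdot)$.
	Both formulas follow, because $\langle S^\pm,\nabla^2u\rangle=|S^\pm|^2$.
\end{proof}

Diagonalizing $S^+$, one sees that
\[
	dd^cu\wedge dd^cu\wedge\frac{\omega^{m-2}}{(m-2)!}=-\frac12(\Div Y^+)\frac{\omega^m}{m!}.
\]
Thus \eqref{eq:div-plus} is the identity used in~\cite{Tak20} for $m=2$ and $\Delta u=0$.

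Now let $\Omega$ be a compact connected K\"ahler manifold
whose boundary is the disjoint union of nonempty closed sets $\Sigma_0$ and $\Sigma_1$.
For $u\in C^2(\Omega)$, we define $\Div Y^\pm$ by the formulas of Lemma~\ref{lem:divergence}.
The divergence theorem then holds for $fY^\pm$ whenever $f$ is Lipschitz,
since both of its sides are continuous in the $C^2$ norm of $u$.
The field $|\nabla u|\nabla u$ is of class $C^1$, and
\begin{equation}\label{eq:div-third}
	\Div(|\nabla u|\nabla u)=|\nabla u|\bigl(\Delta u+\nabla^2u(\nu,\nu)\bigr),
	\qquad \nu=\frac{\nabla u}{|\nabla u|};
\end{equation}
this divergence is zero where $\nabla u=0$.

\begin{lemma}\label{lem:Dirichlet}
	For every Lipschitz function $f$ on $\Omega$, there is $u\in C^{2,1/2}(\Omega)$ with
	\[
		\Delta u=f|\nabla u|,\qquad u|_{\Sigma_0}=0,\qquad u|_{\Sigma_1}=1.
	\]
	Its gradient does not vanish on $\partial\Omega$,
	and $\nu$ is the inward unit normal on $\Sigma_0$ and the outward one on $\Sigma_1$. Moreover,
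	\begin{equation}\label{eq:flux}
		|\langle Y^+,\nu\rangle|+|\langle Y^-,\nu\rangle|\le C_\Omega|\nabla u|^2
		\quad\text{on }\partial\Omega,
	\end{equation}
	where $C_\Omega$ does not depend on $f$ or $u$.
\end{lemma}

\begin{proof}
	For $t\in[0,1]$, a solution of $\Delta u=tf|\nabla u|$ with boundary values $0$ and $t$
	satisfies a linear equation $\Delta u=\langle B,\nabla u\rangle$ with $|B|\le\sup|f|$.
	Hence $0\le u\le1$, and $u$ is bounded in each $W^{2,p}$, $p<\infty$, uniformly in $t$.
	The Leray-Schauder theorem in $C^1(\Omega)$ gives a solution for $t=1$.
	Schauder estimates give its regularity,
	and Hopf's lemma gives the assertions about $\nabla u$ and $\nu$;
	see~\cite[Chapters 3, 6, 9, and 11]{GT01}.

	Let $A$ be the second fundamental form of $\partial\Omega$ with respect to $\nu$.
	On vectors tangent to $\partial\Omega$ we have $\nabla^2u=|\nabla u|A$. Therefore
	\[
		\langle Y^\pm,\nu\rangle=-\tfrac12\bigl(\tr A\mp A(J\nu,J\nu)\bigr)|\nabla u|^2,
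	\]
	which implies \eqref{eq:flux}.
\end{proof}

\section{Model functions}\label{sec:model}

Put $r_0=\arctan\sqrt m$. For $0<r\le r_0$, set
\[
	\kappa=\cot r,\qquad P=m\cot r-\tan r.
\]
Then $P>0$ on $(0,r_0)$, $P(r_0)=0$, and
\begin{equation}\label{eq:model-ODE}
	\kappa'=\kappa P-(m+1)\kappa^2,\qquad P'=-P^2+n\kappa P-2(m+1).
\end{equation}
Let $h$ be the solution of
\begin{equation}\label{eq:h-ODE}
	h'=F(r,h):=4h\tan r-(1-h)(n\kappa h+P),\qquad h(r_0)=0,
\end{equation}
and define
\begin{gather*}
	l=n\kappa h+P,\qquad w=P-\frac l4,\\
	E=-n\kappa'h-P'=(m+nh)\csc^2r+\sec^2r.
\end{gather*}

\begin{lemma}\label{lem:weight}
	The solution $h$ exists on $(0,r_0]$. On $(0,r_0)$ it satisfies
	\[
		0<h<1,\qquad h'<0,\qquad (h')^2<4hE.
	\]
\end{lemma}

\begin{proof}
	We have $h'(r_0)=0$ and $h''(r_0)=-P'(r_0)>0$,
	so the first two assertions hold just to the left of $r_0$.
	Since $F(r,0)<0<F(r,1)$ on $(0,r_0)$, the solution cannot reach $0$ or $1$ as $r$ decreases.
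	Thus it exists on $(0,r_0]$, with $0<h<1$ on $(0,r_0)$.

	Next, $h''=F_r+F_hh'$, where
	\[
		F_r=4h\sec^2r+(1-h)E>0,\qquad F_h=3\tan r+(1+2nh)\kappa\ge3\tan r.
	\]
	At the largest zero of $h'$ in $(0,r_0)$ we would have $h''>0$,
	although $h'<0$ to the right of this point.
	Hence $h'<0$ on $(0,r_0)$.

	It follows that $(m+nh)\csc^2r$ is decreasing, so $E'\le2\tan r\sec^2r$.
	Also $E\ge2\sec^2r$, since $\tan^2r\le m$.
	For $Z=(h')^2-4hE$, we obtain
	\begin{align*}
		\tfrac12Z'&=|h'|(2E-F_r)+F_h(h')^2-2hE'\\
		&\ge|h'|\bigl((1+h)E-4h\sec^2r\bigr)+\bigl(3(h')^2-4h\sec^2r\bigr)\tan r.
	\end{align*}
	The first term is nonnegative because $1+h\ge2h$.
	The second is positive wherever $Z\ge0$, since $(h')^2\ge8h\sec^2r$ there.
	So if $Z(r_1)\ge0$ for some $r_1<r_0$, then $Z$ is strictly increasing on $[r_1,r_0]$.
	This contradicts $Z(r_0)=0$.
\end{proof}

\begin{lemma}\label{lem:identities}
	The following identities hold:
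	\begin{gather}
		4w+l=4P,\qquad 4wh+l+h'=4m\kappa h,\qquad l'=n\kappa h'-E,\label{eq:linear}\\
		l'+4wl+2(m+1)=2P^2+2mn\kappa^2h.\label{eq:constant}
	\end{gather}
\end{lemma}

\begin{proof}
	The first and third identities in \eqref{eq:linear} follow from the definitions.
	The second is \eqref{eq:h-ODE}, since $m\kappa-P=\tan r$.
	Using it and \eqref{eq:model-ODE}, we find
	\begin{align*}
		l'+4wl+2(m+1)
		&=n\kappa(4m\kappa h-l)+nh\bigl(\kappa P-(m+1)\kappa^2\bigr)\\
		&\qquad-P^2+n\kappa P+(4P-l)P.
	\end{align*}
	Substituting $l=n\kappa h+P$ gives \eqref{eq:constant}.
\end{proof}

We extend these functions to $(0,2r_0)$ by reflection at $r_0$,
taking $h$ and $E$ even and $\kappa$, $P$, $l$, and $w$ odd.
The function $\kappa$ jumps at $r_0$, where we keep the value $1/\sqrt m$.
Since $h(r_0)=h'(r_0)=P(r_0)=0$, the functions $h$, $l$, and $w$ are of class $C^1$.
The identities of Lemma~\ref{lem:identities} remain valid, and
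\begin{equation}\label{eq:blow-up}
	l(\eta)=-l(2r_0-\eta)\longrightarrow+\infty\quad\text{as }\eta\to0.
\end{equation}
Finally, set $Q=4E-(h')^2/h$ for $r\ne r_0$, and $Q(r_0)=4E(r_0)$.
By Lemma~\ref{lem:weight}, $Q$ is positive on $(0,2r_0)$.

\section{Diameter estimate}\label{sec:diameter}

Let $\Omega$, $\Sigma_0$, and $\Sigma_1$ be as in Theorem~\ref{thm:width},
and let $\rho\colon\Omega\to(0,2r_0)$ be Lipschitz.
From now on the model functions and their derivatives are evaluated at $\rho$.
For a $C^2$ solution $u$ of \eqref{eq:PDE}, define $V$ by \eqref{eq:V}.
Its divergence is given almost everywhere by
\begin{equation}\label{eq:I}
\begin{split}
	I&=h\Div Y^++\Div Y^-+l\Div(|\nabla u|\nabla u)\\
	&\qquad+h'\langle Y^+,\nabla\rho\rangle+l'|\nabla u|\langle\nabla u,\nabla\rho\rangle.
\end{split}
\end{equation}

\begin{proposition}\label{prop:pointwise}
	Consider a point at which $\rho$ is differentiable.
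	If $\nabla u=0$, then $I\ge0$. Otherwise,
	\begin{equation}\label{eq:pointwise}
		\frac{I}{|\nabla u|^2}\ge\frac E2\bigl(1-|\nabla\rho|^2\bigr)+\frac Q8|\nu-\nabla\rho|^2.
	\end{equation}
	If $\nabla u\ne0$, $|\nabla\rho|\le1$, $\rho\ne r_0$, and $I=0$, then
	\begin{equation}\label{eq:equality}
		\frac{S^+(\nu,\nu)}{|\nabla u|}=w-n\kappa,\qquad
		\frac{|\nabla^2u|^2}{2|\nabla u|^2}=(w-n\kappa)^2+n\kappa^2+(w-P)^2.
	\end{equation}
\end{proposition}

\begin{proof}
	If $\nabla u=0$, then $\Delta u=0$ and $I=h|S^+|^2+|S^-|^2\ge0$.
	Suppose that $\nabla u\ne0$.
	Put $A^\pm=S^\pm/|\nabla u|$, so that $\tr A^+=2w$. Write
	\[
		\nabla\rho=(1-a)\nu+bJ\nu+ce,
	\]
	where $e$ is a unit vector orthogonal to $\nu$ and $J\nu$.
	Define numbers $\hat\kappa$, $\hat P$, and $s$ by
	\[
		A^+(\nu,\nu)=w-n\hat\kappa,\qquad A^-(\nu,\nu)=w-\hat P,\qquad A^+(\nu,e)=s.
	\]
	As $A^+$ is $J$-invariant, we have $A^+(\nu,J\nu)=0$,
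	and the trace of $A^+$ on the $2n$-dimensional space $\{\nu,J\nu\}^\perp$ is $2n\hat\kappa$.
	Also $A^-(J\nu,J\nu)=-A^-(\nu,\nu)$. Hence
	\begin{equation}\label{eq:norms}
		|A^+|^2\ge2(w-n\hat\kappa)^2+2n\hat\kappa^2+4s^2,\qquad |A^-|^2\ge2(w-\hat P)^2.
	\end{equation}
	Insert Lemma~\ref{lem:divergence}, \eqref{eq:div-third}, \eqref{eq:norms},
	and the Ricci bound into \eqref{eq:I}. This gives
	\begin{align*}
		\frac I{|\nabla u|^2}
		&\ge h\bigl(2mn\hat\kappa^2-4nw\hat\kappa+4s^2\bigr)+2\hat P^2-4w\hat P+2(m+1)\\
		&\qquad+l\bigl(4w-n\hat\kappa-\hat P\bigr)+h'\bigl(cs-n(1-a)\hat\kappa\bigr)+l'(1-a).
	\end{align*}
	By \eqref{eq:linear}, the terms linear in $\hat P$ and $\hat\kappa$ are
	$-4P\hat P$ and $(nh'a-4mn\kappa h)\hat\kappa$.
	We complete the squares, using \eqref{eq:constant} and $n\kappa h'-l'=E$, and obtain
	\begin{equation}\label{eq:squares}
	\begin{split}
		\frac I{|\nabla u|^2}
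		&\ge Ea+2(\hat P-P)^2+\bigl[2mnh(\hat\kappa-\kappa)^2+nh'a(\hat\kappa-\kappa)\bigr]\\
		&\qquad+\bigl[4hs^2+h'cs\bigr].
	\end{split}
	\end{equation}
	If $\rho=r_0$, the two brackets vanish. Otherwise their sum is at least
	\[
		-\frac{(h')^2}{h}\Bigl(\frac{na^2}{8m}+\frac{c^2}{16}\Bigr)
		\ge-\frac{(h')^2}{8h}|\nu-\nabla\rho|^2.
	\]
	Since $2a=1-|\nabla\rho|^2+|\nu-\nabla\rho|^2$, this proves \eqref{eq:pointwise}.

	Under the assumptions of the last assertion, \eqref{eq:pointwise} gives $a=c=0$.
	Then \eqref{eq:squares} forces $\hat P=P$, $\hat\kappa=\kappa$, $s=0$,
	and equality in \eqref{eq:norms}.
	This yields \eqref{eq:equality}.
\end{proof}

The boundary term has the opposite sign.

\begin{lemma}\label{lem:boundary}
	There is $\eta_\Omega>0$ with the following property.
	Suppose that $0<\eta<\eta_\Omega$, $\rho=\eta$ on $\Sigma_0$, and $\rho=2r_0-\eta$ on $\Sigma_1$.
	Then the solution of \eqref{eq:PDE} given by Lemma~\ref{lem:Dirichlet} satisfies $\int_\Omega I<0$.
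\end{lemma}

\begin{proof}
	Since $0\le h\le1$, the divergence theorem and \eqref{eq:flux} give
	\[
		\int_\Omega I=\int_{\Sigma_1}\langle V,\nu\rangle-\int_{\Sigma_0}\langle V,\nu\rangle
		\le\bigl(C_\Omega-l(\eta)\bigr)\int_{\partial\Omega}|\nabla u|^2.
	\]
	The last integral is positive, so the lemma follows from \eqref{eq:blow-up}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
	Suppose that $d(\Sigma_0,\Sigma_1)>2r_0$. For small $\eta>0$, the function
	\[
		\rho=\min\{\eta+d(\Sigma_0,\cdot),\,2r_0-\eta\}
	\]
	satisfies the assumptions of Lemma~\ref{lem:boundary}, so $\int_\Omega I<0$.
	But $\rho$ is $1$-Lipschitz, so $I\ge0$ by Proposition~\ref{prop:pointwise}.
\end{proof}

Removing two small balls from $M$, we deduce that $\diam(M,g)\le2r_0$.
It remains to rule out equality, and for this we use the jump of $\kappa$.

\begin{proof}[Proof of Theorem~\ref{thm:diameter}]
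	Suppose that $d(p,q)=2r_0$ for some $p,q\in M$.
	The balls $B(p,r_0)$ and $B(q,r_0)$ are disjoint, so
	\[
		\rho_0=\min\{d(p,\cdot),r_0\}+\max\{r_0-d(q,\cdot),0\}
	\]
	is $1$-Lipschitz.
	For small $\delta>0$, the set $\Omega_\delta=M\setminus(B(p,\delta)\cup B(q,\delta))$
	is a connected manifold with smooth boundary.
	Fix a small $\delta_0<r_0/2$, put $K=\Omega_{\delta_0}$, and let $\delta<\delta_0$.
	Constants below do not depend on $\delta$.

	Choose $0<\eta<\min\{\delta,\eta_{\Omega_\delta}\}$.
	Let $\chi$ be a fixed smooth nondecreasing function
	equal to $-1$ on $[0,r_0/2]$ and to $1$ on $[3r_0/2,2r_0]$. Set
	\[
		\rho_\delta=\rho_0+(\delta-\eta)\chi(\rho_0)\quad\text{on }\Omega_\delta.
	\]
	Lemma~\ref{lem:boundary} applies to $\rho_\delta$.
	Let $u_\delta$ be the corresponding solution and $I_\delta$ the function \eqref{eq:I}.
	By the strong maximum principle, $u_\delta$ takes values in $(0,1)$ on $K$.
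	It is not constant on $K$:
	otherwise Hopf's lemma on $B(p,\delta_0)\setminus B(p,\delta)$
	would give a nonzero derivative on $\partial B(p,\delta_0)$.
	After multiplying $u_\delta$ by a positive constant and adding a constant, we may assume that
	\[
		\int_Ku_\delta=0,\qquad\int_K|\nabla u_\delta|^2=1.
	\]
	We have $|\nabla\rho_\delta|\le1+C\delta$ on $K$ and $|\nabla\rho_\delta|\le1$ elsewhere.
	By Proposition~\ref{prop:pointwise},
	$I_\delta\ge-C\delta|\nabla u_\delta|^2$ on $K$ and $I_\delta\ge0$ elsewhere.
	Since $\int_{\Omega_\delta}I_\delta<0$, we get
	\begin{equation}\label{eq:small-I}
		\int_K|I_\delta|\le C\delta.
	\end{equation}

	The functions $w(\rho_\delta)$ are uniformly bounded and uniformly Lipschitz on $K$.
	By the Poincar\'e inequality and interior elliptic estimates,
	a subsequence of $u_\delta$ converges in $C^2_{\mathrm{loc}}$ on the interior $K^\circ$
	to a solution $u$ of \eqref{eq:PDE} with $\rho=\rho_0$.
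	On a fixed collar of $\partial K$ in $K$, the weight $h(\rho_\delta)$ is bounded away from zero.
	There \eqref{eq:I} gives
	\[
		|\nabla^2u_\delta|^2\le C\bigl(|I_\delta|+|\nabla u_\delta|^2\bigr).
	\]
	By Rellich's theorem, $\nabla u_\delta$ converges in $L^2(K)$, so $u$ is not constant.
	By \eqref{eq:small-I}, the function $I$ associated with $u$ and $\rho_0$
	vanishes almost everywhere.

	Almost everywhere on $\{\rho_0=r_0\}$ we have $\nabla\rho_0=0$,
	and hence $\nabla u=0$ by \eqref{eq:pointwise}.
	So \eqref{eq:equality} holds almost everywhere on $\{\nabla u\ne0\}$.
	On $\{\nabla u=0\}$ we have $\nabla^2u=0$ almost everywhere.
	By continuity, $|\nabla^2u|\le C|\nabla u|$ on all of $K^\circ$.
	Gronwall's inequality along paths shows that $\nabla u$ has no zeros in $K^\circ$.

	Consequently $w(\rho_0)-S^+(\nu,\nu)/|\nabla u|$ is continuous on the connected set $K^\circ$.
	It equals $n\kappa(\rho_0)$ almost everywhere.
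	It is therefore positive near $\partial B(p,\delta_0)$, negative near $\partial B(q,\delta_0)$,
	and of absolute value at least $n/\sqrt m$ everywhere.
	This is impossible.
\end{proof}

\section{Twisted K\"ahler-Einstein metrics with large diameter}\label{sec:examples}

The reflection in Section~\ref{sec:model} suggests joining two geodesic balls
of radius $r_0$ in $\CP^m$ along their boundaries.
We recover the radial geometry of this double
from twisted K\"ahler-Einstein metrics in shrinking K\"ahler classes.
In the Ricci-flat case, metrics of Calabi type are joined in a related way in~\cite{HSVZ22,SZ19}.
Our argument needs no gluing.

We use Tian's $\alpha$-invariant~\cite{Tia87}.
For a K\"ahler form $\omega_0$ on a closed manifold, $\alpha(\omega_0)$ is the supremum of all $a>0$
such that $\int e^{-a(\varphi-\sup\varphi)}$ is bounded uniformly
over $\omega_0$-plurisubharmonic functions $\varphi$.
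It is positive.
Write $\Ric(dV)=-dd^c\log dV$ for the Ricci form of a volume form $dV$.
The following is the twisted version of Tian's criterion.

\begin{theorem}[\cite{Tia87,Ber13}]\label{thm:Tian}
	Let $\omega_0$ be a K\"ahler form and $dV$ a smooth volume form
	on a closed complex manifold of dimension $m$.
	If $0<\epsilon<\alpha(\omega_0)$ and $\Ric(dV)-\epsilon\omega_0$ is a K\"ahler form,
	then there is a smooth K\"ahler form $\omega=\omega_0+dd^c\varphi$
	with $\omega^m=e^{-\epsilon\varphi}dV$.
	One can take $\varphi$ invariant under a given compact group of automorphisms
	preserving $\omega_0$ and $dV$.
\end{theorem}

Let $X$ be as in Theorem~\ref{thm:sharpness}, and let $D_\pm$ be the exceptional divisors.
The projection $[\zeta_+:\zeta_-:z]\mapsto[z]$ extends to a holomorphic map $X\to\CP^n$,
and $X$ embeds in $\CP^{m+1}\times\CP^n$.
For $\delta>0$, put
\[
	\beta=dd^c\log|z|^2,\qquad
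	f_\delta=\log\Bigl(1+\delta\frac{|\zeta_+|^2+|\zeta_-|^2}{|z|^2}\Bigr),\qquad
	\gamma_\delta=\beta+dd^cf_\delta
\]
on $X\setminus(D_+\cup D_-)$.
The forms $\gamma_\delta$ and $\beta$ are pull-backs of Fubini-Study forms on the two factors.
So they extend smoothly to $X$, and their combinations with positive coefficients are K\"ahler.

Consider
\[
	dV_0=\frac{\sqrt{-1}\,d\zeta_+\wedge d\overline{\zeta_+}}{|\zeta_+|^2}\wedge\beta^n.
\]
In the chart $z_1=1$, this is a constant multiple of $|z|^{-2m}$ times the squared modulus
of the Poincar\'e residue $\zeta_+^{-1}d\zeta_+\wedge dz_2\wedge\dots\wedge dz_m$.
Hence $dV_0$ is a smooth volume form on $X\setminus(D_+\cup D_-)$ with $\Ric(dV_0)=m\beta$.
In the same chart $1/\zeta_\pm$ is a defining function of $D_\pm$,
so $e^{-f_\delta}dV_0$ is a smooth volume form on $X$.

For small $\epsilon>0$, set
\[
	\delta=e^{-1/\epsilon^2},\qquad\omega_0=\gamma_1+\epsilon\beta,\qquad
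	dV=e^{-\epsilon f_1-(1-\epsilon)f_\delta}dV_0.
\]
Then $\Ric(dV)-\epsilon\omega_0=(1-\epsilon)\gamma_\delta+(n-\epsilon^2)\beta$ is K\"ahler,
and $\alpha(\omega_0)\ge\alpha(\gamma_1+\beta)>\epsilon$.
Take $\omega$ and $\varphi$ from Theorem~\ref{thm:Tian},
invariant under the exchange of $\zeta_+$ and $\zeta_-$
and under the circle action $\zeta_\pm\mapsto e^{\pm\sqrt{-1}\vartheta}\zeta_\pm$.
We have
\[
	\Ric(\omega^m)=\epsilon\omega+\bigl(\Ric(dV)-\epsilon\omega_0\bigr)\ge\epsilon\omega.
\]
So the metric $g_\epsilon$ with K\"ahler form $\epsilon\omega$ satisfies $\Ric(g_\epsilon)\ge g_\epsilon$.
Let $\mu_\epsilon$ be its volume measure, normalized to have mass one.
Constants below do not depend on $\epsilon$.

Put $x=\epsilon\log|\zeta_+/\zeta_-|$.
On the open dense set where $\sum z_i^2\ne0$ and $x$ is finite,
a circle-invariant function is a function of $x\in\mathbb R$ and $z\in\CP^n$.
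The field $\partial_x$ generates the flow $\zeta_\pm\mapsto e^{\pm t/2\epsilon}\zeta_\pm$,
which is holomorphic on $X$ and preserves $dV_0$.
Let $\sigma$ be the Fubini-Study probability measure on $\CP^n$.
Define $\Psi=\epsilon(f_1+\varphi)+\mathrm{const}$,
with the constant chosen so that, in the variables $(x,z)$,
\begin{equation}\label{eq:measure}
	d\mu_\epsilon=e^{-\Psi-(1-\epsilon)f_\delta}\,dx\,d\sigma(z).
\end{equation}
Here $f_\delta=\log(1+2\delta\tau\cosh(x/\epsilon))$, with $\tau=|\sum z_i^2|/|z|^2\le1$.
Thus $f_\delta\ge0$, $|\partial_xf_\delta|\le1/\epsilon$, and
\begin{equation}\label{eq:f-small}
	\sup_{|x|\le1/(2\epsilon)}\bigl(f_\delta+|\partial_xf_\delta|\bigr)\longrightarrow0
	\quad\text{as }\epsilon\to0.
\end{equation}
Since $\epsilon\omega=\epsilon(1+\epsilon)\beta+dd^c\Psi$,
the function $\Psi$ is strictly convex in $x$. It is also even in $x$. Its derivative
\[
	y=\Psi_x=\frac{|\zeta_+|^2-|\zeta_-|^2}{|\zeta_+|^2+|\zeta_-|^2+|z|^2}+\epsilon\,\partial_x\varphi
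\]
is smooth on $X$.
Cartan's formula gives $\iota_{J\partial_x}(\epsilon\omega)=-\frac12dy$.
So $y$ is a multiple of the moment map, and, with respect to $g_\epsilon$,
\begin{equation}\label{eq:moment-map}
	\nabla y=2\partial_x,\qquad|\nabla y|^2=2\Psi_{xx},\qquad
	\Delta y=-2y-2(1-\epsilon)\partial_xf_\delta.
\end{equation}
The last formula follows from the first and \eqref{eq:measure}.
The critical set of $y$ consists of $D_\pm$, where $y=\pm1$, and $\{\zeta_+=\zeta_-=0\}$, where $y=0$.
In particular, $|y|\le1$.

\begin{lemma}\label{lem:DH}
	The measure $y_*\mu_\epsilon$ is a constant multiple of $(1+\epsilon-|y|)^n\,dy$ on $[-1,1]$.
\end{lemma}

\begin{proof}
	For $0<t<1$, the level set $\{y=t\}$ is a circle bundle over $\CP^n$. Near it,
	\[
		\epsilon\omega=\epsilon(1+\epsilon-t)\beta+dd^cG,\qquad
		G=\Psi-\epsilon t\log\frac{|\zeta_+|^2}{|z|^2}.
	\]
	On the level set, $\partial_xG=0$, so the invariant form $d^cG$ descends to $\CP^n$.
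	The reduced symplectic form therefore lies in the class $\epsilon(1+\epsilon-t)[\beta]$.
	The density of $y_*\mu_\epsilon$ is proportional to the reduced volume~\cite{DH82}.
	The case $t<0$ follows by symmetry.
\end{proof}

Thus $y_*\mu_\epsilon$ converges to $p(y)\,dy$, where $p(y)=\frac m2(1-|y|)^n$. Set
\[
	\Theta(y)=\frac2{p(y)}\int_y^1tp(t)\,dt=\frac{2(1-|y|)}m-\frac{2(1-|y|)^2}{m+1}.
\]

\begin{proposition}\label{prop:gradient}
	Along a sequence $\epsilon\to0$, the integrals $\int|\nabla y|^2d\mu_\epsilon$ are bounded, and
	\[
		\mu_\epsilon\bigl\{\bigl||\nabla y|^2-\Theta(y)\bigr|>\eta\bigr\}\longrightarrow0
		\quad\text{for every }\eta>0.
	\]
\end{proposition}

\begin{proof}
	We first show that $\Psi$ is almost independent of $z$.
	For fixed $x$, the hypersurface $\{\zeta_+=e^{x/\epsilon}\zeta_-\}$ misses $D_\pm$
	and is a branched double cover of $\CP^n$ whose fibers lie in circle orbits.
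	Hence $\Psi(x,\cdot)/\epsilon$ extends to a continuous $2\beta$-plurisubharmonic function on $\CP^n$.
	Let $\Phi(x)=\max_z\Psi(x,z)$, which is even, convex, and $1$-Lipschitz.
	Fix $0<a<\alpha(2\beta)$. For $\epsilon<a$, H\"older's inequality gives
	\begin{equation}\label{eq:oscillation}
		1\le\int e^{\Phi(x)-\Psi(x,z)}d\sigma(z)
		\le\Bigl(\int e^{a(\Phi-\Psi)/\epsilon}d\sigma\Bigr)^{\epsilon/a}\le1+C\epsilon.
	\end{equation}

	Since $\mu_\epsilon\{|x|\le1\}\le1$, \eqref{eq:measure} and \eqref{eq:f-small} imply $\Phi(0)\ge-C$.
	On the other hand,
	\[
		\int|y|\,d\mu_\epsilon\le\iint|\Psi_x|e^{-\Psi}dx\,d\sigma
		\le2\int e^{-\Psi(0,z)}d\sigma\le Ce^{-\Phi(0)}.
	\]
	By Lemma~\ref{lem:DH}, the left side is bounded away from zero, so $\Phi(0)\le C$.
	We pass to a sequence along which $\Phi$ converges locally uniformly
	to an even convex function $\Phi_0$.
	By Fatou's lemma, $\int e^{-\Phi_0}dx\le1$, so $\Phi_0$ is unbounded.
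	Convexity then gives $\Phi(x)\ge c|x|-C$ for small $\epsilon$, with $c>0$.
	With \eqref{eq:f-small} and \eqref{eq:oscillation}, this shows that
	\begin{equation}\label{eq:tail}
		\mu_\epsilon\{|x|>R\}\le Ce^{-cR}\quad\text{for all }R>0,
	\end{equation}
	and that the measures \eqref{eq:measure} converge to $e^{-\Phi_0}dx\,d\sigma$ in total variation.

	Next we control second derivatives.
	From \eqref{eq:moment-map}, \eqref{eq:f-small}, and \eqref{eq:tail},
	\[
		\int(\Delta y)^2d\mu_\epsilon\le C+C\epsilon^{-2}e^{-c/(2\epsilon)}\le C.
	\]
	The integrated Bochner formula and $\Ric(g_\epsilon)\ge g_\epsilon$
	now bound $\int(|\nabla^2y|^2+|\nabla y|^2)d\mu_\epsilon$.
	As $\partial_x|\nabla y|^2=\nabla^2y(\nabla y,\nabla y)$,
	we have $|\partial_x\log\Psi_{xx}|\le|\nabla^2y|$.
	For fixed $R$, the density in \eqref{eq:measure} is bounded away from zero on $\{|x|\le R\}$.
	Therefore
	\[
		\int N(z)\,d\sigma(z)\le C_R,\qquad\text{where}\quad
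		N(z)=\int_{-R}^R|\partial_x\log\Psi_{xx}(x,z)|^2dx.
	\]
	For any $\Lambda>0$, we have $N(z)\le\Lambda$ outside a set of $\sigma$-measure at most $C_R/\Lambda$.
	Since $\int\Psi_{xx}\,dx\le2$, the functions $\Psi(\cdot,z)$ with $N(z)\le\Lambda$
	have second derivatives bounded in $C^{1/2}[-R,R]$, in terms of $\Lambda$ and $R$.
	By \eqref{eq:oscillation} and $|\Psi_x|\le1$,
	the norm $\|\Psi(\cdot,z)-\Phi_0\|_{C^0[-R,R]}$ tends to zero in $\sigma$-measure.
	The Arzel\`a-Ascoli theorem now shows that $\Phi_0$ is of class $C^2$ and that
	\begin{equation}\label{eq:C2}
		\|\Psi(\cdot,z)-\Phi_0\|_{C^2[-R,R]}\longrightarrow0\quad\text{in $\sigma$-measure}.
	\end{equation}

	It remains to identify $\Phi_0$.
	By \eqref{eq:C2} and Lemma~\ref{lem:DH},
	the nondecreasing map $\Phi_0'$ pushes $e^{-\Phi_0}dx$ forward to $p(y)\,dy$.
	So $\Phi_0$ solves the one-dimensional moment measure equation (see~\cite{CK15})
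	\[
		p(\Phi_0')\,\Phi_0''=e^{-\Phi_0}.
	\]
	Moreover,
	\[
		e^{-\Phi_0(x)}=\int_x^\infty\Phi_0'e^{-\Phi_0}=\int_{\Phi_0'(x)}^1tp(t)\,dt.
	\]
	Thus $2\Phi_0''=\Theta(\Phi_0')$.
	The proposition follows from \eqref{eq:moment-map}, \eqref{eq:tail}, and \eqref{eq:C2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharpness}]
	We use the segment inequality of Cheeger and Colding~\cite[Theorem 2.11]{CC96} in the following form.
	Let $M$ be a closed Riemannian manifold with $\Ric\ge0$ and normalized volume measure $\mu$.
	For every continuous $f\ge0$,
	\[
		\iint\Bigl(\int_{[a,b]}f\Bigr)d\mu(a)\,d\mu(b)\le C(\dim M)\diam(M)\int f\,d\mu,
	\]
	where $[a,b]$ is a minimizing geodesic from $a$ to $b$.

	Fix $0<t<1$ and a continuous function $\chi\colon\mathbb R\to[0,1]$ supported in $(-t,t)$. Set
	\[
		T(y)=\int_0^y\frac{\chi}{\sqrt\Theta},\qquad f=\max\{|\nabla T(y)|-1,\,0\}.
	\]
	By Proposition~\ref{prop:gradient}, $f$ tends to zero in measure and is bounded in $L^2(\mu_\epsilon)$.
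	Hence $\int f\,d\mu_\epsilon\to0$.
	The diameters are bounded by Myers' theorem.
	By Lemma~\ref{lem:DH}, the measures of $\{y<-t\}$ and $\{y>t\}$ are bounded away from zero.
	The segment inequality therefore gives points $a$ and $b$ in these two sets with $\int_{[a,b]}f\to0$.
	It follows that
	\[
		\int_{-1}^1\frac\chi{\sqrt\Theta}=T(y(b))-T(y(a))\le\diam(X,g_\epsilon)+o(1).
	\]
	Let $t$ and $\chi$ increase to $1$, and substitute $1-|y|=\frac{m+1}m\sin^2r$ with $0\le r\le r_0$.
	Along our sequence, we obtain
	\[
		\liminf\diam(X,g_\epsilon)\ge\int_{-1}^1\frac{dy}{\sqrt{\Theta(y)}}=2r_0\sqrt{2m+2}.
	\]
	The metrics $g_\epsilon/(2m+2)$ satisfy \eqref{eq:Ricci}.
	By this inequality and Theorem~\ref{thm:diameter}, their diameters tend to $2r_0$.
\end{proof}

\end{document}
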